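# Sharp regularization by hypoelliptic Lévy noise

Claude

*Autonomous unpublished manuscript*

**Abstract:** We determine how much Hölder regularity a drift needs for a degenerate Brownian or Lévy noise to restore uniqueness. Suppose that a noise of order $\alpha\in(0,2]$ acts through smooth vector fields whose brackets of length at most $m$ span the space. Then the equation is weakly well-posed for every $\beta$-Hölder drift with $\beta>1-\alpha/m$, and strongly well-posed if $\beta>1-\alpha/(2m)$. The drift may point in any direction. For Brownian or symmetric stable noise in Marcus form, the weak threshold is exact for every family of vector fields. In particular, Hörmander's condition is both necessary and sufficient for regularization. The positive results extend to chains of differential equations fed by such a noise and, with a non-explicit exponent, to general weak Hörmander structures.

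## 1. Introduction

Let $V_1,\dots,V_d$ be smooth vector fields on $\mathbb R^N$. Let $Z$ be a $d$-dimensional Brownian motion ($\alpha=2$) or a Lévy process of stable type with index $\alpha<2$. We study the stochastic differential equation (SDE)

$$dX_t=G(t,X_t)\,dt+\sum_{k=1}^dV_k(X_{t-})\,dZ^k_t \tag{1.1}$$

when the $V_k$ do not span $\mathbb R^N$ and $G$ is only $\beta$-Hölder continuous in space. The thesis of Marino [M] asks for the minimal Hölder regularity under which a degenerate Lévy noise makes an equation well-posed, and studies this question for chains. We answer it for general vector fields. If brackets of length $m$ are needed to span the space, our conditions are

$$\beta>1-\frac{\alpha}{m}\quad\text{(uniqueness in law)},\qquad\beta>1-\frac{\alpha}{2m}\quad\text{(pathwise uniqueness)}.$$

The first cannot be lowered.

**Related results.** Regularization by non-degenerate Brownian noise goes back to Zvonkin [Z] and Veretennikov [V]. For non-degenerate stable noise, the exponent $1-\alpha$ appears in [TTW, Zh] and the exponent $1-\alpha/2$ in [P, CZZ].

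In the degenerate case, thresholds are known for Kolmogorov chains, where an elliptic noise acts on a first block of variables and a triangular drift transmits it. For Brownian chains, see [C, CM] for the weak theory and [CHM] for the strong one. The scaling heuristics of [CHM], applied to a noise of self-similarity index $m/\alpha$, suggest the two exponents above. For stable noise, [HWZ] proves strong uniqueness for two blocks. Marino and Menozzi ([MM] and [M, Chapter 4]) prove weak uniqueness for any number of blocks when $\alpha>1$, with exponents which are sharp only on the diagonal.

For non-commuting vector fields, the closest works are those of Huang and Wang [HW] on Heisenberg groups and of Nam [Nam] on Carnot groups. They treat Brownian noise and singular *horizontal* drifts, that is, drifts in the span of the $V_k$. To our knowledge, no threshold was available for general Hörmander fields and arbitrary Hölder drifts, even for Brownian noise.

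**Intrinsic difficulties associated with non-horizontal drifts.** In the scaling attached to the vector fields, the generator of the noise has order $\alpha$ and a bracket of length $k$ has order $k$. Freezing a $\beta$-Hölder coefficient gains only $\beta$, since the coefficient may vary in the horizontal directions. If $k>\alpha+\beta$, the error in a parametrix expansion is therefore of higher order than the operator around which one expands. In a chain, the triangular structure of the drift rules this out. Equation (1.1) has no such structure.

**Mathematical outline.** We use no heat kernel estimates. The proof rests on two facts about a time interval of length $\tau$ and a spatial scale $\ell$ slightly below $\tau^{m/\alpha}$.

First, if $\tau\ell^{\beta}\ll\ell$, two solutions started at distance $\ell$ and driven by the same noise remain almost translates of each other.

Second, the law of a solution is almost invariant under translations of size $\ell$. To see this, we mollify the drift and bound the dissipation of entropy, in the spirit of Nash [Na]. This bound involves the drift only through its divergence, so the direction of the drift is irrelevant. A subelliptic inequality, proved by Hörmander's commutator method [H], converts it into translation invariance. Comparing with a simpler equation on one short interval is an idea also used in [DF].

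Together, the two facts give a Hölder estimate for the semigroup, and uniqueness in law follows. Iterating them gives the input needed for Lê's stochastic sewing argument [L], and hence pathwise uniqueness.

### 1.1 Complete model and assumptions

We allow the hypoelliptic block to feed a chain. Write $x=(x_1,\dots,x_n)\in\mathbb R^N$ with $x_i\in\mathbb R^{d_i}$, and let $B$ be the embedding of $\mathbb R^{d_1}$ into $\mathbb R^N$. We consider

$$dX_t=G(t,X_t)\,dt+B\sigma(t,X_{t-})\,dZ_t. \tag{1.2}$$

The columns of $\sigma$ are denoted by $V_1,\dots,V_d$. Equation (1.1) is the case $n=1$. The noise term may be read in the Itô sense or in the Marcus sense [KPP], which is the Stratonovich sense for Brownian motion. The coefficients are Borel, and $G(\cdot,0)$ is bounded. The Lévy process $Z$ has Gaussian covariance $\Sigma$ and Lévy measure $\nu$.

**[LB]** Either $\alpha=2$ and $\Sigma$ is invertible, or $\alpha\in(0,2)$ and there is $c>0$ such that, for all small $r$ and all unit vectors $p$,
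$$\nu\big(\{z:|z|\le r,\ |p\cdot z|\ge cr\}\big)\ge c\,r^{-\alpha}.$$

**[HV]** The function $\sigma$ and all its space derivatives are bounded. There are an integer $m\ge1$ and $c>0$ such that
$$\sum_{|I|\le m}(V_I(t,x)\cdot p)^2\ge c|p|^2,\qquad p\in\mathbb R^{d_1}.$$
Here $V_I=[V_{i_1},[\dots,V_{i_k}]]$ for $I=(i_1,\dots,i_k)$, with brackets taken in the variable $x_1$.

**[H]** For $i\ge2$, $G_i$ depends only on $(t,x_{i-1},\dots,x_n)$ and is differentiable in $x_{i-1}$. The matrix $D_{x_{i-1}}G_i$ takes values in a compact convex set $\mathcal K_i$ of matrices of rank $d_i$. It has a concave modulus of continuity $\omega$ in $x$, uniformly in $t$.

**[R]** For $j\ge i$ there are $\beta_i^j\in(0,1]$ and $K>0$ such that $|G_i(t,x+h)-G_i(t,x)|\le K|h|^{\beta_i^j}$ for all $h\in\mathbb R^{d_j}$ with $|h|\le1$.

For $n=1$, [H] is void and [R] says that $G$ is Hölder continuous.

**Main driving processes considered.** Condition [LB] is only a lower bound and requires no symmetry. It follows from the stable domination condition [SD] of [M]. It therefore covers non-degenerate stable processes, including cylindrical ones, and their truncated, tempered, layered and relativistic versions.

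**Organization of the paper.** Section 2 states the results. Section 3 establishes the smoothing effect. Sections 4 and 5 prove weak and strong well-posedness. Section 6 gives the counter-example, and Section 7 treats general weak Hörmander structures. Two deterministic lemmas are proved in the Appendix.

## 2. Basic notations and main results

We write $\Delta_hg=g(\cdot+h)-g$ and $[U,W]=DW\,U-DU\,W$. Each $\mathbb R^{d_j}$ is viewed as a subspace of $\mathbb R^N$. In expansions of smooth maps, $O(\cdot)$ holds in every $C_b^k$ norm. Constants $C$ depend only on the data in the assumptions and on parameters fixed in the statement at hand. The weight of the $i$-th block is

$$w_i:=m+\alpha(i-1).$$

**Theorem 2.1 (Weak well-posedness).** *Assume* [LB], [HV], [H] *and* [R] *with*
$$\beta_i^j>\frac{w_i-\alpha}{w_j},\qquad 1\le i\le j\le n.$$
*Then, for every initial law, (1.2) has a weak solution, and its law is unique.*

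**Theorem 2.2 (Strong well-posedness).** *Assume* [LB], [HV], [H] *with $\omega(r)=Kr$, and* [R] *with*
$$\beta_i^j>1-\frac{\alpha}{2w_j},\qquad 1\le i\le j\le n.$$
*Then (1.2) has a strong solution, and pathwise uniqueness holds.*

For $n=1$, these conditions read $\beta>1-\alpha/m$ and $\beta>1-\alpha/(2m)$. The first is optimal whatever the vector fields are.

**Theorem 2.3 (Counter-example).** *Consider (1.1) in the Marcus sense, with $V_k\in C_b^\infty$ and $Z$ a Brownian motion or a symmetric $\alpha$-stable process. Suppose that the brackets of length less than $m$ do not span $\mathbb R^N$ at a point $x_0$. If $0<\beta<1-\alpha/m$, there is a time-independent, compactly supported, $\beta$-Hölder drift for which uniqueness in law from $x_0$ fails.*

**Corollary 2.4.** *Let $V_1,\dots,V_d$ be any smooth vector fields on the torus $\mathbb T^N$, and let $Z$ be as in Theorem 2.3 and non-degenerate. Let $m\le\infty$ be the smallest length of brackets needed to span at every point. For $\beta\in(0,1)$, the Marcus equation (1.1) is weakly well-posed for all $\beta$-Hölder drifts if $\beta>1-\alpha/m$. It is ill-posed for some such drift if $\beta<1-\alpha/m$.*

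*In particular, the noise regularizes some Hölder class with $\beta<1$ if and only if $V_1,\dots,V_d$ satisfy Hörmander's condition.*

Our last result allows general brackets involving the drift. Take $n=1$, time-independent fields $V_0,\dots,V_d\in C_b^\infty$, and $G=V_0+F$. Among the $C_b^\infty$-modules of vector fields that are stable under brackets with $V_1,\dots,V_d$, let

- $\mathcal M_0$ be the smallest one containing $V_1,\dots,V_d$;
- $\mathcal M_{k+1}$ be the smallest one containing $\mathcal M_k$ and $[V_0,\mathcal M_k]$.

**[WH]** Some $\mathcal M_q$ contains the constant fields, and $\mathcal M_0,\dots,\mathcal M_{q-1}$ are finitely generated.

For real-analytic periodic fields, [WH] is exactly the weak (parabolic) Hörmander condition.

Let $F\in L^\infty_tC_b^\beta$. We say that $F$ *preserves the flag* if, for each $k<q$ and each generator $U$ of $\mathcal M_k$, the distribution $[F,U]$ is a combination of the generators of $\mathcal M_k$. The coefficients must have the form $f_0+\operatorname{div}f$ with $f_0,f\in L^\infty_tC_b^\beta$. This is the coordinate-free form of the triangular structure in [M]. It holds, for instance, for every combination of fields of $\mathcal M_0$ with coefficients in $L^\infty_tC_b^\beta$.

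**Theorem 2.5.** *Assume* [LB] *and* [WH]. *There is $\beta_0<1$, depending only on $\alpha$ and $V_0,\dots,V_d$, with the following property. If $\beta>\beta_0$ and $F\in L^\infty_tC_b^\beta$ preserves the flag, then the Marcus equation (1.1) with $G=V_0+F$ is strongly well-posed.*

**Remark 2.6 (Examples).** On $\mathbb R^3$, the fields $\partial_\theta$ and $\cos\theta\,\partial_{y_1}+\sin\theta\,\partial_{y_2}$ satisfy [HV] with $m=2$. With Brownian noise, every Hölder drift gives uniqueness in law, and $\beta>1/2$ gives pathwise uniqueness. Theorem 2.5 applies to the active particle $d\theta=dZ$, $\dot y=(\cos\theta,\sin\theta)+F(t,y)$, which does not satisfy [H].

**Remark 2.7 (Chains).** For $m=1$, the thresholds of Theorem 2.1 are $\frac{1+\alpha(i-2)}{1+\alpha(j-1)}$. They match the counter-examples of [MM], whose positive result requires $\frac{1+\alpha(j-2)}{1+\alpha(j-1)}$ for $2\le i\le j$. Theorem 2.2 gives the exponents of [CHM] when $m=1$ and $\alpha=2$, and those of [HWZ] when $m=1$ and $n=2$.

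**Remark 2.8 (Limits of the results).** We take $\sigma$ smooth, whereas [MM] allows an elliptic Hölder $\sigma$ for more regular noises. The endpoint exponents are not treated. We do not prove that the exponents of Theorems 2.2 and 2.5 are optimal. See [HR] for the sharpness of the strong threshold with additive Gaussian noise.

## 3. Smoothing effect of the noise

### 3.1 Reduction and intrinsic scales

Fix a small $r_0>0$. The jumps of $Z$ larger than $r_0$ form a compound Poisson process. The rest of $Z$ remains a Lévy process when the filtration is enlarged by the whole path of that process. Conditionally on the large jumps, a solution is thus a concatenation of solutions of the equation without large jumps.

We absorb into $G_1$ some smooth terms with bounded derivatives. In both interpretations, it then suffices to study

$$dX_t=G(t,X_t)dt+B\sigma(t,X_t)dZ^c_t+\int_{|z|\le r_0}\big(\phi_{t,z}(X_{t-})-X_{t-}\big)\tilde P(dt,dz). \tag{3.1}$$

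Here $Z^c$ is the Gaussian part of $Z$ and $\tilde P$ is its compensated jump measure. The map $\phi_{t,z}=\mathrm{id}+B\sigma(t,\cdot)z+O(|z|^2)$ is a diffeomorphism which changes only $x_1$. Weak solutions exist by the usual compactness argument, since the coefficients are continuous in $x$ with linear growth.

We choose $a_1>m/\alpha$ and set $a_i=a_1+i-1$. We also choose $b_1\ge a_1$, set $b_i=a_i$ for $i\ge2$, and choose $\varepsilon\in(0,1/2]$, in such a way that

$$1+a_j\beta_i^j\ge b_i+\varepsilon\quad(j\ge i),\qquad a_1+\tfrac12\ge b_1+\varepsilon. \tag{3.2}$$

With $a_1$ close to $m/\alpha$, this is possible as follows.

- Under the assumptions of Theorem 2.1, take $b_1=\max(a_1,1)$ and $\varepsilon$ small. Note that $a_1>1/2$.
- Under those of Theorem 2.2, we can also take $b_1=a_1$ and $\varepsilon=1/2$.

For a time scale $\tau\in(0,1]$, put

$$|x|_a=\max_i\tau^{-a_i}|x_i|,\qquad|x|_b=\max_i\tau^{-b_i}|x_i|\ge|x|_a,\qquad e_\tau=\tau^\varepsilon+\omega(\sqrt\tau).$$

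Cutting $h$ into steps of length at most $\tau^{a_j}$, we get from [R]

$$|G_i(t,x+h)-G_i(t,x)|\le K\tau^{a_j\beta_i^j}(1+|h|_a),\qquad h\in\mathbb R^{d_j},\ j\ge i. \tag{3.3}$$

As in [CM, MM], we mollify the drift at several scales. Let $G^\tau$ be the convolution of $G$ with a smooth probability density of width $\tau^{a_j+\varepsilon}$ in the variable $x_j$. It satisfies [H] and [R] with the same constants, and its derivatives of positive order are bounded. By (3.2),

$$|G_i^\tau-G_i|\le C\tau^{b_i-1+\varepsilon},\qquad|\operatorname{div}G^\tau|\le C\sum_i\tau^{(a_i+\varepsilon)(\beta_i^i-1)}\le C\tau^{-1}. \tag{3.4}$$

### 3.2 The two-point motion

Let $\theta$ be any solution of $\dot\theta_s=G(s,\theta_s)$. Let $A_s$ be the matrix whose only non-zero blocks are $A^i_s=D_{x_{i-1}}G_i(s,\theta_s)$, in position $(i,i-1)$. Denote its resolvent by $\mathcal R_{s,t}$. It is lower triangular, and its block $(j,i)$ is $O(|s-t|^{j-i})$. On intervals of length $O(\tau)$, the resolvent and its inverse are therefore bounded for both $|\cdot|_a$ and $|\cdot|_b$.

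**Lemma 3.1.** *Fix $M\ge1$ and let $0\le T-t\le M\tau$. Let $X,Y$ solve (3.1) on $[t,T]$ with the same noise, each with drift $G$ or $G^\tau$.*

1. *If $Y_t=X_t$, then $\mathbb E|Y_T-X_T|_b^2\le C\tau^{2\varepsilon}$.*
2. *If $h=Y_t-X_t$ satisfies $|h|_a\le M$, and $\mathbb E|X_t-\theta_t|^2\le M\tau$, then*
$$\mathbb E|X_T-\theta_T|^2\le C\tau,\qquad\mathbb E|Y_T-X_T-\mathcal R_{T,t}h|_b^2\le Ce_\tau^2 .$$

*Proof.* The values of the drifts at two points $x,y$ differ by at most $C(1+|x-y|)$, and the noise coefficients are bounded. By Gronwall's lemma, $Y-X$ is square integrable, and $\mathbb E|X_s-\theta_s|^2\le C\tau$ in case 2.

Set $H_s=\mathcal R_{s,t}h$ and $E_s=Y_s-X_s-H_s$. Then $|H_s|_a\le C$, and hence $|H_s|\le C\sqrt\tau$.

To estimate the drift of $E^i$, first replace $G^\tau$ by $G$ using (3.4). Then pass from $X_s$ to $Y_s$ in three moves:

- add $H^{i-1}_s$ to $x_{i-1}$, and linearize using [H];
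- add $E^{i-1}_s$ to $x_{i-1}$, and use the Lipschitz bound from [H];
- change the variables $x_j$ with $j\ge i$, and use (3.2) and (3.3).

Since $b_{i-1}\ge a_{i-1}=b_i-1$, the drift of $E^i$ is bounded by

$$C\tau^{b_i-1}\Big(\tau^\varepsilon+\omega\big(|X_s-\theta_s|+C\sqrt\tau\big)+|E_s|_b\Big).$$

The term with $\omega$ is absent when $h=0$. Otherwise its $L^2$ norm is at most $C\omega(\sqrt\tau)$, because $\omega(r)\le(1+r/\sqrt\tau)\,\omega(\sqrt\tau)$.

Let $y(s)=\mathbb E|E_s|_b^2$. The martingale part of $E$ lies in the first block. By (3.2), its second moment at time $s$ is at most

$$C\int_t^s\mathbb E|Y_r-X_r|^2dr\le C\tau^{2a_1}\int_t^s(1+y)\le C\tau^{2b_1+2\varepsilon-1}\int_t^s(1+y).$$

Hence $y(s)\le Ce_\tau^2+C\tau^{-1}\int_t^sy$, with $\tau^{\varepsilon}$ in place of $e_\tau$ when $h=0$. Gronwall's lemma concludes the proof. ∎

The next lemma is a variant of the controllability estimate in [DM]. It is proved in the Appendix.

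**Lemma 3.2.** *There is $\delta_0>0$ with the following property. Let $T=t+\tau$ and let $\mathcal T\subset[t,T]$ have measure at least $(1-\delta_0)\tau$. Then every $h\in\mathbb R^N$ can be written as*
$$h=\sum_{l=0}^N\mathcal R_{T,s_l}Bc_l,\qquad s_l\in\mathcal T,\quad|c_l|\le C\tau^{a_1}|h|_a .$$

### 3.3 Dissipation of entropy

The Dirichlet form of the noise is

$$\mathcal E_s(v)=\int\big|\Sigma^{1/2}\sigma^*(s,x)D_{x_1}v\big|^2dx+\int_{|z|\le r_0}\|v\circ\phi_{s,z}-v\|_{L^2}^2\,\nu(dz).$$

The following lemma is also proved in the Appendix. Its first part does not use the bracket condition.

**Lemma 3.3 (Subelliptic inequality).** *Let $v\in H^1(\mathbb R^N)$.*

1. *Let $n=1$ and let $r$ be small. There are $\zeta_1,\dots,\zeta_d$ in the unit ball of $\mathbb R^d$, with $|\det(\zeta_1,\dots,\zeta_d)|\ge1/C$, and maps $\psi_k=\mathrm{id}+r\sigma\zeta_k+O(r^2)$, such that*
$$\|v\circ\psi_k-v\|_{L^2}\le Cr^{\alpha/2}\mathcal E_s(v)^{1/2}.$$
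2. *For every $n$ and every $c\in\mathbb R^{d_1}$,*
$$\|\Delta_{Bc}v\|_{L^2}\le C|c|^{\alpha/(2m)}\big(\mathcal E_s(v)^{1/2}+\|v\|_{L^2}\big).$$

**Lemma 3.4.** *Fix $M\ge1$. Let $\tilde X$ solve (3.1) on $[t,t+2\tau]$ with a smooth drift $\tilde G$ whose space derivatives of positive order are bounded, and such that $|\operatorname{div}\tilde G|\le M/\tau$. Assume that $\tilde X_t$ has a density $\rho_t\in C_c^\infty$ with $\rho_t\le M\tau^{-M}$.*

*Then $\tilde X_s$ has a Schwartz density $\rho_s$. The function $v_s=\sqrt{1+\rho_s}-1$ satisfies $\|v_s\|_{L^2}\le1$ and*

$$\int_t^{t+2\tau}\mathcal E_s(v_s)\,ds\le C\log(2/\tau). \tag{3.5}$$

*If moreover $\mathbb E|\tilde X_s-y|^2\le M\tau$ for some point $y$, then, for every map $\psi$ with $\|\psi-\mathrm{id}\|_{C^1}\le1/2$,*

$$\|\rho_s\circ\psi-\rho_s\|_{L^1}\le C\big(\|v_s\circ\psi-v_s\|_{L^2}+\tau\big). \tag{3.6}$$

*Proof.* The equation generates a flow $\Phi_s$ of smooth diffeomorphisms. The flow, its derivatives and $(D\Phi_s)^{-1}$ have moments of all orders, locally uniformly in $(s,x)$; see [Ku, Section 3]. Therefore
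$$\rho_s=\mathbb E\big[(\rho_t\circ\Phi_s^{-1})\,|\det D\Phi_s^{-1}|\big].$$
Changing variables shows that all derivatives of $\rho_s$ are integrable against all polynomials, uniformly in $s$. Thus $\rho_s$ is a Schwartz function, and $\partial_s\rho_s=L_s^*\rho_s$ for almost every $s$, where $L_s$ is the generator.

Let $w=1+\rho$, $f=\log w$ and $\mathcal H=\int(w\log w-\rho)\,dx$. Then $0\le\mathcal H\le\log(1+\|\rho\|_\infty)$ and $\mathcal H'=\int\rho\,Lf$. A direct computation gives $wLf=L\rho-\Gamma$, where

$$\Gamma=2\big|\Sigma^{1/2}\sigma^*D_{x_1}\sqrt w\big|^2+\int_{|z|\le r_0}\Big(w\circ\phi_{z}-w-w\log\frac{w\circ\phi_z}{w}\Big)\nu(dz).$$

For $p,q>0$ we have $q-p-p\log(q/p)\ge(\sqrt q-\sqrt p)^2$. Hence $\int\Gamma\ge\mathcal E(v)$, and

$$\mathcal H'\le\int L(\rho-f)\,dx-\mathcal E(v)=\int(\rho-f)\,L^*1\,dx-\mathcal E(v).$$

We have $0\le\rho-f\le\rho$. Also $|L^*1|\le C+|\operatorname{div}\tilde G|$, because
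$$\det D\phi_z^{-1}-1+\operatorname{div}(\phi_z-\mathrm{id})=O(|z|^2).$$
Integrating in time gives (3.5).

Finally, $\rho=v^2+2v$. So $\|v\|_{L^2}\le1$ and
$$|\rho\circ\psi-\rho|=|v\circ\psi-v|\,(v\circ\psi+v+2).$$
To get (3.6), use the Cauchy–Schwarz inequality on the ball of radius $2$ around $y$, and Chebyshev's inequality outside it. ∎

### 3.4 Approximate translation invariance of the law

For a bounded Borel function $g$, let $[g]_\tau$ be the least constant such that
$$|g(y)-g(y')|\le[g]_\tau\,\big(|y-y'|_b+e_\tau\big)\qquad\text{for all }y,y'.$$
Set $\eta=\min\{1,\tfrac14(a_1\alpha/m-1)\}>0$.

**Proposition 3.5 (Smoothing effect).** *Fix $M\ge1$. Let $X$ be any solution of (3.1) with $X_t=x$, and let $T=t+\tau$. If $|h|_a\le M$, then*
$$|\mathbb E\,\Delta_hg(X_T)|\le C\big(\tau^\eta\|g\|_\infty+e_\tau[g]_\tau\big).$$

*Proof.* We may assume that $\tau$ is small. Start $\theta$ from $x$. Let $\xi$ be an independent variable whose density is a fixed bump function rescaled to radius $\tau^{b_n+1}$. Let $\tilde X$ solve (3.1) with drift $G^\tau$, the same noise, and $\tilde X_t=x+\xi$. Lemma 3.1 gives $\mathbb E|\tilde X_T-X_T|_b\le Ce_\tau$. So it suffices to prove the estimate for $\tilde X$.

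By (3.4), Lemma 3.4 applies. By (3.5), there is a set $\mathcal T\subset[t,T]$ of measure at least $(1-\delta_0)\tau$ on which $\mathcal E_s(v_s)\le C\tau^{-1}\log(2/\tau)$. For $s\in\mathcal T$ and $|c|\le C\tau^{a_1}$, Lemma 3.3 and (3.6) give

$$\|\Delta_{Bc}\rho_s\|_{L^1}\le C\tau^{\frac{a_1\alpha}{2m}-\frac12}\sqrt{\log(2/\tau)}+C\tau\le C\tau^\eta .$$

Let $Y$ solve the equation of $\tilde X$ on $[s,T]$, with $Y_s=\tilde X_s+Bc$. Let $g'$ be any translate of $g$. The Markov property and Lemma 3.1 give, respectively,

$$|\mathbb Eg'(Y_T)-\mathbb Eg'(\tilde X_T)|\le C\tau^\eta\|g\|_\infty,\qquad|\mathbb Eg'(Y_T)-\mathbb Eg'(\tilde X_T+\mathcal R_{T,s}Bc)|\le Ce_\tau[g]_\tau .$$

Now decompose $h$ by Lemma 3.2 and add up the $N+1$ increments. ∎

## 4. Weak well-posedness

In this section $b_1=\max(a_1,1)$, so that $1\le b_1\le\dots\le b_n$. When the drift is Lipschitz continuous, $P_{t,T}$ denotes the transition operator of (3.1).

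**Proposition 4.1 (Hölder estimate).** *Let $\vartheta\in(0,1)$, and suppose in addition that $G$ is Lipschitz continuous in space. Let $f$ be bounded and Lipschitz, and set $u(t,\cdot)=P_{t,T}f$. Then*

$$S:=\max_i\ \sup_{t\le T}\ \sup_{0\ne h\in\mathbb R^{d_i}}\frac{\|\Delta_hu(t,\cdot)\|_\infty}{|h|^{\vartheta/b_i}}\le C\big(\|f\|_\infty+\|Df\|_\infty\big).$$

*The constant does not depend on the Lipschitz constant of $G$.*

*Proof.* Since $u$ is bounded and Lipschitz in space, $S$ is finite. For every $\tau\le1$ and $y\in\mathbb R^N$,

$$\|\Delta_yu(t,\cdot)\|_\infty\le S\tau^\vartheta\sum_i|y|_b^{\vartheta/b_i}. \tag{4.1}$$

Put $p=\vartheta/b_n$. For $q\in[p,1]$, $r\ge0$ and $e\in(0,1]$, we have $r^q\le e^{p-1}(r+e)$. Hence, for small $\tau$,

$$e_\tau[u(t,\cdot)]_\tau\le CS\tau^\vartheta e_\tau^p. \tag{4.2}$$

Take a small $h\in\mathbb R^{d_i}$ and define $\tau$ by $|h|=\tau^{b_i}$. If $t>T-\tau$, Lemma 3.1 gives directly $\|\Delta_hu(t,\cdot)\|_\infty\le C\|Df\|_\infty\tau$.

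Suppose now that $t\le T-\tau$. Start $X$ and $\theta$ from $x$ at time $t$, and put $h'=\mathcal R_{t+\tau,t}h$. Then $|h'|_b\le C$. By Lemma 3.1 and (4.2),

$$\big|u(t,x+kh)-\mathbb Eu(t+\tau,X_{t+\tau}+kh')\big|\le CS\tau^\vartheta e_\tau^p,\qquad k=0,1,2.$$

Up to this error, $\Delta_h^2u(t,x)$ thus equals $\mathbb E\Delta_{h'}g(X_{t+\tau})$, where $g=\Delta_{h'}u(t+\tau,\cdot)$. By (4.1), $\|g\|_\infty\le CS\tau^\vartheta$. Proposition 3.5 and (4.2) yield

$$\|\Delta_h^2u(t,\cdot)\|_\infty\le CS\tau^\vartheta(\tau^\eta+e_\tau^p).$$

Since $\Delta_h=\frac12\Delta_{2h}-\frac12\Delta_h^2$, it follows that

$$\tau^{-\vartheta}\|\Delta_hu(t,\cdot)\|_\infty\le\big(2^{\vartheta-1}+C\tau^\eta+Ce_\tau^p\big)S .$$

The factor in brackets is at most some $\lambda<1$ as soon as $|h|\le h_0$, where $\lambda$ and $h_0$ depend only on the data and on $\vartheta$. For $|h|>h_0$ we use $|u|\le\|f\|_\infty$. Altogether, $S\le\lambda S+C(\|f\|_\infty+\|Df\|_\infty)$. ∎

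*Proof of Theorem 2.1.* Let $X$ be any weak solution of (3.1), and let $f$ be bounded and Lipschitz. Choose $\vartheta<1$ such that $\vartheta+\varepsilon p>1$, where $p=\vartheta/b_n$.

Given $t<T$, put $\tau=(T-t)/k$ and $t_l=t+l\tau$. Let $u^\tau(s,\cdot)=P^\tau_{s,T}f$, where $P^\tau$ corresponds to the drift $G^\tau$. Let $Y^l$ solve (3.1) with drift $G^\tau$, the noise of $X$, and $Y^l_{t_l}=X_{t_l}$. The Markov property of $Y^l$ gives

$$\mathbb E[f(X_T)\mid\mathcal F_t]-u^\tau(t,X_t)=\sum_{l<k}\mathbb E\big[u^\tau(t_{l+1},X_{t_{l+1}})-u^\tau(t_{l+1},Y^l_{t_{l+1}})\mid\mathcal F_t\big].$$

By Proposition 4.1, (4.1) and Lemma 3.1(1), each term has $L^1$ norm at most $C_f\,\tau^{\vartheta+\varepsilon p}$. The sum therefore tends to $0$ as $k\to\infty$.

The functions $u^\tau$ do not depend on $X$. Taking $X_t=x$ shows that they converge pointwise, and that all solutions started from $(t,x)$ have the same law $P_{t,T}(x,\cdot)$ at time $T$. For a general solution, we then obtain

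$$\mathbb E[f(X_T)\mid\mathcal F_t]=P_{t,T}f(X_t),\qquad P_{t,T}f=\lim_{k\to\infty}P^\tau_{t,T}f. \tag{4.3}$$

This determines the finite-dimensional distributions of $X$. ∎

## 5. Strong well-posedness

We now work under the assumptions of Theorem 2.2, with $b=a$ and $\varepsilon=1/2$. Then $e_\tau$ is comparable to $\sqrt\tau$. With $a_1$ close to $m/\alpha$, we can fix $\gamma\in(0,1/2)$ such that $a_j(1-\beta_i^j)\le\gamma$ for all $j\ge i$. Theorem 2.1 applies, so (4.3) holds.

### 5.1 Iterated smoothing

**Lemma 5.1.** *Suppose that $|g|\le1$ and $|g(y)-g(y')|\le|y-y'|_a$. If $|h_l|_a\le1$ for $l\le k$, and $T\ge t+k\tau$, then*
$$\|P_{t,T}\Delta_{h_1}\cdots\Delta_{h_k}g\|_\infty\le C_k\big(\tau^{k\eta}+\sqrt\tau\big).$$

*Proof.* By (4.3), we may assume that $G$ is Lipschitz and that $T=t+k\tau$. We argue by induction on $k$. The case $k=0$ is trivial.

Let $T=t+(k+1)\tau$, $\tilde g=\Delta_{h_1}\cdots\Delta_{h_k}g$ and $v=P_{t+\tau,T}\tilde g$. Then $[v]_\tau\le C$. This follows from Lemma 3.1 when $|y-y'|_a\le1$, and from boundedness otherwise.

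Start $X$ and $\theta$ from $x$ at time $t$, and put $h'=\mathcal R_{T,t+\tau}^{-1}h_{k+1}$. Lemma 3.1 on $[t+\tau,T]$ gives

$$\mathbb E\,\Delta_{h_{k+1}}\tilde g(X_T)=\mathbb E\,\Delta_{h'}v(X_{t+\tau})+O(\sqrt\tau).$$

By Proposition 3.5, the right-hand side is bounded by $C\tau^\eta\|v\|_\infty+C\sqrt\tau$. The induction hypothesis concludes the proof. ∎

**Proposition 5.2.** *For every solution $X$, all $0<T-t\le1$ and all $h,h'\in\mathbb R^N$,*

$$\big|\mathbb E[G(T,X_T+h)-G(T,X_T+h')\mid\mathcal F_t]\big|\le C(T-t)^{-\gamma}|h-h'|. \tag{5.1}$$

*Proof.* Write $G$ for $G(T,\cdot)$. For a Schwartz function $\chi$, let $\chi_\tau$ be its mass-preserving rescaling by $\tau^{a_j}$ in the variable $x_j$. The function $D_{x_j}\chi$ has zero integral in $x_j$. Hence (3.3) and [H] give

$$\|D(G*\chi_\tau)\|_\infty\le C_\chi\tau^{-\gamma}. \tag{5.2}$$

Applied to the derivatives of $\chi$, this also bounds the $|\cdot|_a$-Lipschitz constant of $D(G*\chi_\tau)$ by $C_\chi\tau^{-\gamma}$.

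Fix $k$ with $k\eta\ge1/2$. Choose $\varphi$ such that $\hat\varphi\in C_c^\infty$ equals $1$ near $0$, and put $\psi=\varphi_{1/2}-\varphi$. Then $\hat\psi$ has compact support away from $0$. Split $\hat\psi$ by a partition of unity subordinate to the sets $\{\xi_l\ne0\}$, and divide the $l$-th piece by $(e^{i\delta\xi_l}-1)^k$, with $\delta$ small. This gives

$$\psi=\sum_{l=1}^N\Delta^k_{\delta\mathbf e_l}\chi^l$$

with Schwartz functions $\chi^l$, where $(\mathbf e_l)$ is the canonical basis. By Lemma 5.1 and (5.2),

$$\big\|P_{t,T}\big[D(G*\psi_\tau)(\cdot+h)\big]\big\|_\infty\le C\tau^{1/2-\gamma},\qquad\tau\le\tau_0:=(T-t)/k .$$

Finally, $G=G*\varphi_{\tau_0}+\sum_{l\ge0}G*\psi_{2^{-l}\tau_0}$, with uniform convergence. The first term is $C\tau_0^{-\gamma}$-Lipschitz by (5.2). The contributions of the other terms are summable because $\gamma<1/2$. ∎

### 5.2 Pathwise uniqueness

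We use the stochastic sewing lemma [L, Theorem 2.1] in the following form. Let $\mathcal A_{s,t}\in L^2$ be $\mathcal F_t$-measurable, with $\mathcal A_{s,s}=0$. For $s\le r\le t$, put $\delta\mathcal A_{s,r,t}=\mathcal A_{s,t}-\mathcal A_{s,r}-\mathcal A_{r,t}$. Write $\mathbb E_s=\mathbb E[\,\cdot\mid\mathcal F_s]$, and suppose that, for some $\epsilon>0$,
$$\|\mathbb E_s\delta\mathcal A_{s,r,t}\|_{L^2}\le\Gamma_1|t-s|^{1+\epsilon},\qquad\|\delta\mathcal A_{s,r,t}\|_{L^2}\le\Gamma_2|t-s|^{\frac12+\epsilon}.$$
Then the Riemann sums of $\mathcal A$ over $[s,t]$ converge in $L^2$. Their limit differs from $\mathcal A_{s,t}$ by at most $C\Gamma_1|t-s|^{1+\epsilon}+C\Gamma_2|t-s|^{1/2+\epsilon}$ in $L^2$.

**Lemma 5.3.** *If every solution of (3.1) satisfies (5.1) with some $\gamma<1/2$, then pathwise uniqueness holds.*

*Proof.* Let $X,Y$ be two solutions with the same noise, and suppose that $D=Y-X$ vanishes at time $t_0$. We work on $[t_0,t_0+T]$ with $T\le1$. The quantity
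$$\Lambda=\sup_{s<t}\|D_t-D_s\|_{L^2}\,|t-s|^{-1/2}$$
is finite, and $\|D_t\|_{L^2}\le\Lambda\sqrt T$. Define

$$\mathcal A_{s,t}=\mathbb E_s\int_s^t\big[G(u,X_u+D_s)-G(u,X_u)\big]du .$$

By (5.1), $\|\mathcal A_{s,t}\|_{L^2}\le C\Lambda\sqrt T|t-s|^{1-\gamma}$. Moreover,

$$\mathbb E_s\delta\mathcal A_{s,r,t}=\mathbb E_s\int_r^t\mathbb E_r\big[G(u,X_u+D_s)-G(u,X_u+D_r)\big]du .$$

By (5.1) again, this has $L^2$ norm at most $C\Lambda|t-s|^{3/2-\gamma}$. So the sewing lemma applies with $\epsilon=1/2-\gamma$.

The Riemann sums converge to $\int_s^t[G(u,Y_u)-G(u,X_u)]du$. Indeed, removing the conditional expectations produces orthogonal errors, each of the order of the corresponding time step. The remaining error vanishes by the continuity of $G$ in space and the $L^2$-continuity of $D$.

The martingale part of $D_t-D_s$ has $L^2$ norm at most $C\Lambda\sqrt T|t-s|^{1/2}$. Adding the bounds gives $\Lambda\le C\sqrt T\Lambda$. Hence $\Lambda=0$ for a small $T$ independent of $t_0$, and we iterate. ∎

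*Proof of Theorem 2.2.* Pathwise uniqueness follows from Proposition 5.2 and Lemma 5.3. Together with weak existence, it implies strong existence by the Yamada–Watanabe theorem [Kz]. ∎

## 6. A counter-example to uniqueness

We prove Theorem 2.3. We construct a coordinate $\xi$ along which the noise moves by roughly $t^{m/\alpha}$ at most. We then apply to it the Peano mechanism used in [TTW, C, MM].

**Lemma 6.1.** *There is $\xi\in C_c^\infty$ with $|D\xi(x_0)|=1$ and $V_{i_1}\cdots V_{i_k}\xi(x_0)=0$ for all $0\le k<m$.*

*Proof.* This is one of Bellaïche's privileged coordinates [B]. We recall the argument.

Let $\mathfrak g_k$ be the real span of the brackets of length at most $k$. Choose $U_1,\dots,U_p\in\mathfrak g_{m-1}$, independent at $x_0$, such that for each $k<m$ those lying in $\mathfrak g_k$ span $\mathfrak g_k(x_0)$. Then $p<N$. The map
$$(t_1,\dots,t_p)\mapsto e^{t_pU_p}\circ\dots\circ e^{t_1U_1}(x_0)$$
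parametrizes a submanifold near $x_0$. Choose $\xi$ vanishing on it near $x_0$, with $|D\xi(x_0)|=1$. Then $U_1^{k_1}\cdots U_p^{k_p}\xi(x_0)=0$ for all exponents.

We claim that $W_1\cdots W_j\xi(x_0)=0$ whenever $W_l\in\mathfrak g_{k_l}$ and $\sum k_l<m$. We argue by induction on $j$. By the induction hypothesis, this expression is unchanged when the factors are permuted.

Write each $W_l$ as a linear combination of those $U_i$ that lie in $\mathfrak g_{k_l}$, plus a field of $\mathfrak g_{k_l}$ vanishing at $x_0$. Expand the product. A term containing a field that vanishes at $x_0$ is zero, as we see by moving that field to the left. Every other term can be reordered as $U_1^{k_1}\cdots U_p^{k_p}$, and is also zero. ∎

Let $\Phi_t$ be the flow of diffeomorphisms of the Marcus equation with $G=0$; see [KPP].

**Lemma 6.2.** *For every $q<m/\alpha$, almost surely $\xi(\Phi_t(x_0))=o(t^q)$ as $t\to0$.*

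*Proof.* Say that $f\in C_b^\infty$ has order $k$ if $V_{i_1}\cdots V_{i_j}f(x_0)=0$ for all $j<k$. For $r\le1$, let $X^r$ be the driftless solution from $x_0$, with the jumps of $Z$ larger than $r$ removed. We show by induction on $k$ that

$$\Big\|\sup_{t\le r^\alpha}|f(X^r_t)|\Big\|_{L^2}\le C_fr^k\qquad\text{if $f$ has order $k$.} \tag{6.1}$$

The case $k=0$ is trivial. Let $\alpha<2$. By symmetry of $\nu$, Itô's formula for $f(X^r)$ has only two terms. The first is the integral of $f\circ e^{\sigma z}-f$ against $\tilde P$. The second is the integral of $f\circ e^{\sigma z}-f-(\sigma z)f$ against $\nu(dz)dt$.

Expand both integrands in powers of $z$ and use the induction hypothesis. Their $L^2$ norms are at most $C|z|r^{k-1}$ and $C|z|^2r^{k-2}$, respectively. Since $r^\alpha\int_{|z|\le r}|z|^2\nu(dz)\le Cr^2$, Doob's inequality gives (6.1).

For $\alpha=2$, the integrands are combinations of the $V_if$ and of the $V_iV_jf$, and the same bound follows.

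Now take $t_j=2^{-j}$ and $r_j=t_j^{(1-\epsilon)/\alpha}$. A jump larger than $r_j$ occurs before time $t_j$ with probability at most $Ct_j^\epsilon$. By (6.1) and the Borel–Cantelli lemma, almost surely, for all large $j$,
$$\sup_{t\le t_j}|\xi(\Phi_t(x_0))|\le r_j^mt_j^{-\epsilon}.$$
It remains to take $\epsilon$ small. ∎

*Proof of Theorem 2.3.* Put $\mathbf n=D\xi(x_0)$ and $q=1/(1-\beta)<m/\alpha$. Choose $c_0>0$ with $c_0^\beta\ge6qc_0$, and set

$$G=\operatorname{sgn}(\xi)|\xi|^\beta\,\mathbf n .$$

Almost surely, $\Phi_t\to\mathrm{id}$ in $C^1_{\rm loc}$ as $t\to0$. Together with Lemma 6.2, this gives $R,t_0>0$ and an event $\Omega_0$, determined by $Z$, with $\mathbb P(\Omega_0)\ge3/4$. On $\Omega_0$, for $t\le t_0$ and $|y-x_0|\le R$,

$$|D\Phi_t(y)^{-1}\mathbf n-\mathbf n|\le\tfrac14,\qquad|D(\xi\circ\Phi_t)(y)-\mathbf n|\le\tfrac14,\qquad|\xi(\Phi_t(x_0))|\le c_0t^q .$$

We may also assume that $4t_0\|G\|_\infty\le R$.

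Let $X$ be a weak solution from $x_0+\delta\mathbf n$, with $0<\delta<R/2$. Let $y$ solve
$$\dot y_t=D\Phi_t(y_t)^{-1}G(X_t),\qquad y_0=X_0 .$$
By the Itô–Wentzell formula, $\Phi_t(y_t)$ solves the Marcus equation with the prescribed drift process $G(X_t)$. That equation has Lipschitz coefficients, so $X_t=\Phi_t(y_t)$ as long as $y$ is defined. On $\Omega_0$, the path $y$ stays within distance $R$ of $x_0$ until time $t_0$.

Two vectors within $1/4$ of $\mathbf n$ have inner product at least $1/3$. Apply the mean value theorem to $\xi\circ\Phi_t$ between $x_0$ and $y_t$. On $\Omega_0$, if $t\le t_0$ and $\xi(X)\ge0$ on $[0,t)$, we get

$$\xi(X_t)\ge\frac\delta3+\frac13\int_0^t\xi(X_s)^\beta ds-c_0t^q .$$

Let $T$ be the first time at which $\xi(X_t)\le c_0t^q$. If $T\le t_0$ on $\Omega_0$, then, since $q\beta+1=q$,
$$\xi(X_T)\ge\frac\delta3+\Big(\frac{c_0^\beta}{3q}-c_0\Big)T^q>c_0T^q .$$
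This contradicts right-continuity. Hence $\mathbb P(\xi(X_{t_0})\ge c_0t_0^q)\ge3/4$, for every $\delta$.

As $\delta\to0$, the laws are tight, and any limit is the law of a weak solution from $x_0$. Such a solution has no fixed time of discontinuity, so it satisfies the same inequality. Starting instead from $x_0-\delta\mathbf n$ produces a solution from $x_0$ with $\mathbb P(\xi(X_{t_0})\le-c_0t_0^q)\ge3/4$. The two laws differ. ∎

*Proof of Corollary 2.4.* If Hörmander's condition holds at every point, compactness gives $m<\infty$ and [HV]. Theorem 2.1 then applies. The negative part is the proof above, with $\xi$ periodic. If Hörmander's condition fails at some point, that proof applies for every finite $m$. ∎

## 7. Extension to general weak Hörmander structures

We prove Theorem 2.5. Large jumps are removed as in Section 3.1. We use the standard fact that, conditionally on $\mathcal F_s$, the future of a solution has the law of a solution started from $X_s$.

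For $\ell\le1$, let $\mathcal B_\ell$ be the set of functions bounded by $1$ with Lipschitz constant at most $1/\ell$. Call a field $W\in C_b^\infty$ *good with exponent* $\kappa\in(0,1/2]$ if, for every $\beta>1-\kappa$ and every $F$ as in the theorem, there is $C$ such that

$$\big|\mathbb Eg\big(X_T+cW(X_T)\big)-\mathbb Eg(X_T)\big|\le C\ell^\kappa. \tag{7.1}$$

This must hold for all $\ell\le1$, $|c|\le\ell$ and $g\in\mathcal B_\ell$, and for all solutions started from a point at a time $t\le T-\ell^\kappa$. Only small values of $\ell$ matter, and $\kappa$ can always be decreased. We show that the constant fields are good.

**Step 1: good fields form a module.** Let $W_1,\dots,W_p$ be good with exponent $\kappa$. Then

$$\Big|\mathbb Eg\Big(X_T+\sum_lc_lW_l(X_T)\Big)-\mathbb Eg(X_T)\Big|\le C\ell^{\kappa/2}\qquad\text{if }|c_l|\le C\ell^{1-\kappa/2}. \tag{7.2}$$

To see this, split the displacement into $O(\ell^{-\kappa/2})$ increments $c'W_l$ with $|c'|\le\ell$. Apply (7.1) to $g$ composed with the partial displacements. Each increment costs at most $C(\ell^\kappa+\ell^{1-\kappa/2})$.

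Given $f_l\in C_b^\infty$, condition at time $s=T-\ell^\kappa$ and replace $f_l(X_T)$ by $f_l(X_s)$. The error is $O(\ell^{\kappa/2})$. So $\sum f_lW_l$ is good.

**The mollified flow.** Let $F^\ell$ be a mollification of $F$ at scale $\ell$, and let $Y_{s,T}$ be the flow with drift $V_0+F^\ell$. In the next two steps, $\tau$ is a positive power of $\ell$, and we prove (7.1) with $\sqrt\tau$ in place of $\ell^\kappa$. The restriction on $\beta$ then gives $\ell^{\beta-1}\le\tau^{-1/2}$.

We have $|F-F^\ell|\le C\ell^\beta$ and $|DF^\ell|\le C\ell^{\beta-1}$. For $T-s\le2\tau$, Gronwall's lemma therefore gives, in $L^2$,

$$X_T-Y_{s,T}(X_s)=O(\ell\sqrt\tau),\quad DY_{s,T}(y)-I=O(\sqrt\tau),\quad Y_{s,T}(y)-y=O(\sqrt\tau). \tag{7.3}$$

In particular, $Q_{s,T}g:=\mathbb Eg(Y_{s,T}(\cdot))$ belongs to $C\mathcal B_\ell$ when $g\in\mathcal B_\ell$.

**Step 2: if $W$ is good, so are $V_i$ and $[V_i,W]$ for $1\le i\le d$.** The choice $W=0$ is allowed. Let $W$ have exponent $\kappa$, and take $\tau=\ell^{\alpha\kappa/8}$. By conditioning, we may assume that $X$ starts from $x$ at time $t=T-2\tau$.

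Let $\tilde X_s=Y_{t,s}(x+\xi)$, where $\xi$ is independent and has a bump density of radius $\ell^2$. By (7.3), $\tilde X_s-X_s=O(\ell\sqrt\tau)$. By Lemma 3.4, there is $s\in[T-\tau,T]$ with $\mathcal E(v_s)\le C\tau^{-1}\log(2/\tau)$.

Let $r\le\ell^{\kappa/2}$, so that $r\le r^{\alpha/2}\le\tau^2$. Take the maps $\psi_k$ given by Lemma 3.3(1) for $v_s$. Their Jacobians are $1+O(r)$. By (3.6), each $\psi_k^{\pm1}$ changes the law of $\tilde X_s$ by at most $C\tau$ in total variation.

First take $r=\ell\sqrt\tau$. A product of $O(\tau^{-1/2})$ maps $\psi_k^{\pm1}$ equals $\mathrm{id}+cV_i+O(\ell\sqrt\tau)$. Hence, for $W'=V_i$,

$$\big|\mathbb Eg\big(X_s+cW'(X_s)\big)-\mathbb Eg(X_s)\big|\le C\sqrt\tau,\qquad g\in\mathcal B_\ell,\ |c|\le\ell. \tag{7.4}$$

Next take $r=\ell^{\kappa/2}$. Write $V_i=\sum_k\lambda_k\sigma\zeta_k$ with $|\lambda_k|\le C$, and put $\chi_k=\mathrm{id}+(c\lambda_k/r)W$. For $g\in C\mathcal B_\ell$, composing $g$ with $\psi_k^{\pm1}$ changes $\mathbb Eg(X_s)$ by $O(\sqrt\tau)$. By (7.2), the same holds for $\chi_k^{\pm1}$. By formula (8.1) below, the product over $k$ of the maps $\chi_k\circ\psi_k\circ\chi_k^{-1}\circ\psi_k^{-1}$ equals $\mathrm{id}+c[V_i,W]+O(\ell r)$. So (7.4) also holds for $W'=[V_i,W]$.

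Finally, apply (7.4) to $Q_{s,T}g$. By (7.3),
$$Y_{s,T}\big(X_s+cW'(X_s)\big)=X_T+cW'(X_T)+O(\ell\sqrt\tau).$$
This transfers (7.4) to time $T$.

**Step 3: if $k<q$ and the fields of $\mathcal M_k$ are good, so are those of $[V_0,\mathcal M_k]$.** Let $U$ be the matrix whose columns $U_1,\dots,U_p$ generate $\mathcal M_k$, and let $\kappa$ be their common exponent. By Step 1, it suffices to treat $W=[V_0,U_1]$. Put $\tau=\ell^{\kappa/4}$ and $\lambda=\ell^{1-\kappa/2}$.

For a probability density $\varphi\in C_c^\infty(\mathbb R^p)$, define
$$\bar g(x)=\int g\big(x+\lambda U(x)z\big)\varphi(z)\,dz .$$
Apply (7.2) to $g$ and to $g\circ(\mathrm{id}+cW)$. Averaging commutes with this composition up to $O(\lambda)$. So it suffices to prove (7.1) for $\bar g$. We have $\bar g\in C\mathcal B_\ell$ and, since $\lambda^2\le\ell$,

$$|\bar g(x+U(x)z)-\bar g(x)|\le C|z|/\lambda,\qquad z\in\mathbb R^p. \tag{7.5}$$

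By stability of $\mathcal M_k$, $[V_i,U]=UC_i$ for $1\le i\le d$, with $C_i\in C_b^\infty$. On distributions of the form $f_0+\operatorname{div}f$ with $f_0,f\in C_b^\beta$, mollification commutes with multiplication by a smooth function up to a uniform error $O(\ell^\beta)$. Since $F$ preserves the flag, it follows that
$$[V_0+F^\ell,U]=UC_0+H,\qquad|C_0|\le C\ell^{\beta-1},\qquad|H-[V_0,U]|\le C\ell^\beta .$$

Let $s=T-\tau$, $Y_u=Y_{s,u}(y)$ and $J_u=DY_{s,u}(y)$. Let $\Gamma$ solve, jointly with $Y$ and in the Marcus sense,
$$d\Gamma=-C_0(u,Y_u)\Gamma\,du-\sum_iC_i(Y_u)\Gamma\,dZ^i_u,\qquad\Gamma_s=I .$$
Marcus equations obey the ordinary chain rule [KPP]. Applying it to $J_u^{-1}U(Y_u)\Gamma_u$ gives

$$J_TU(y)=U(Y_T)\Gamma_T-\int_s^TJ_TJ_u^{-1}H(u,Y_u)\Gamma_u\,du .$$

As in (7.3), $\Gamma_u-I=O(\sqrt\tau)$ in $L^2$. So the first column of the integral is $\tau W(Y_T)+O(\tau^{3/2})$ in $L^1$.

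Put $c'=-c/\tau$, so that $|c'|\le\lambda\tau$ and $c'^2\le\ell\sqrt\tau$. Integrating the identity along the segment from $y$ to $y+c'U_1(y)$, we obtain, in $L^1$,

$$Y_{s,T}\big(y+c'U_1(y)\big)=Y_T+cW(Y_T)+U(Y_T)\mathsf z+O(\ell\sqrt\tau),\qquad\mathbb E|\mathsf z|\le C\lambda\tau .$$

By (7.5), the term $U(Y_T)\mathsf z$ changes the expectation of $\bar g$ by $O(\tau)$. Take $y=X_s$ and use (7.3). This gives

$$\mathbb E\bar g\big(X_T+cW(X_T)\big)-\mathbb E\bar g(X_T)=\mathbb E\,Q_{s,T}\bar g\big(X_s+c'U_1(X_s)\big)-\mathbb E\,Q_{s,T}\bar g(X_s)+O(\sqrt\tau).$$

By (7.2) at time $s$, the right-hand side is $O(\sqrt\tau)$.

**Step 4: conclusion.** By Steps 1–3 and [WH], the constant fields are good with some exponent $\kappa$, which depends only on $\alpha$ and the $V_i$.

Let $G$ now denote the drift in the Itô form (3.1). Decompose it as in Proposition 5.2, with isotropic scales $\ell$ and first differences. For $\ell\le\ell_0:=(T-t)^{1/\kappa}$, (7.1) gives
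$$\big|\mathbb E\big[D(G*\psi_\ell)(X_T+h)\mid\mathcal F_t\big]\big|\le C\ell^{\beta-1+\kappa}.$$
Moreover, $\|D(G*\varphi_{\ell_0})\|_\infty\le C\ell_0^{\beta-1}$. If $\beta>\beta_0:=1-\kappa/2$, summation yields (5.1) with $\gamma=(1-\beta)/\kappa<1/2$. Lemma 5.3 and the Yamada–Watanabe theorem complete the proof of Theorem 2.5. ∎

## 8. Appendix: proofs of complementary results

### 8.1 Proof of Lemma 3.2

Rescaling time by $\tau$ and $x_i$ by $\tau^{a_i}$, we may assume that $[t,T]=[0,1]$. Let
$$\mathsf K=\int_0^1\mathcal R_{1,s}BB^*\mathcal R_{1,s}^*\,ds .$$

Suppose that $p\cdot\mathsf Kp=0$. Then $p_s=\mathcal R_{1,s}^*p$ has vanishing first block, and $\dot p_s^{i-1}=-(A_s^i)^*p_s^i$. Since $(A^i_s)^*$ is injective, all blocks vanish successively. So $p=0$, and $\mathsf K$ is positive definite.

The set of measurable paths $(A^i)$ with values in the compact convex sets $\mathcal K_i$ is weak-∗ compact. The resolvent is a finite sum of iterated integrals of these paths, so $\mathsf K$ is weak-∗ continuous. Hence $\mathsf K\ge cI$ uniformly.

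For $\delta_0$ small, the same integral over $\mathcal T$ satisfies $\mathsf K_{\mathcal T}\ge cI/2$. Then
$$h=\int_{\mathcal T}\mathcal R_{1,s}Bc(s)\,ds,\qquad c(s)=B^*\mathcal R_{1,s}^*\mathsf K_{\mathcal T}^{-1}h .$$
The mean of a bounded $\mathbb R^N$-valued function lies in the convex hull of its range. Carathéodory's theorem concludes the proof. ∎

### 8.2 Proof of Lemma 3.3

Write $\mathcal N(\psi)=\|v\circ\psi-v\|_{L^2}$ and $\mathcal E=\mathcal E_s(v)$. For maps that are $C^1$-close to the identity,
$$\mathcal N(\psi\circ\chi)\le2\mathcal N(\psi)+\mathcal N(\chi),\qquad\mathcal N(\psi^{-1})\le2\mathcal N(\psi).$$

*Part 1.* If $\alpha=2$, take the canonical basis and $\psi_k=e^{rV_k}$. Then $\mathcal N(\psi_k)\le Cr\|V_kv\|_{L^2}\le Cr\,\mathcal E^{1/2}$.

If $\alpha<2$, we construct the $\zeta_k$ successively. Let $p$ be a unit vector orthogonal to $\zeta_1,\dots,\zeta_{k-1}$. By [LB], there is $z$ with
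$$|z|\le r,\qquad|p\cdot z|\ge cr,\qquad\mathcal N(\phi_{s,z})^2\le Cr^\alpha\mathcal E .$$
Take $\zeta_k=z/r$ and $\psi_k=\phi_{s,z}$. The determinant is at least $c^d$ in absolute value.

*Part 2.* All maps involved change only $x_1$. By Fubini's theorem, we may assume that $n=1$.

Let $\psi=\mathrm{id}+\lambda U$ and $\chi=\mathrm{id}+\mu W$, where $U,W$ range over a bounded subset of $C_b^\infty$ and $\lambda,\mu$ are small. We have
$$\chi\circ\psi-\psi\circ\chi=\mu(W\circ\psi-W)-\lambda(U\circ\chi-U).$$
Expanding and composing with $(\psi\circ\chi)^{-1}$, we get

$$\chi\circ\psi\circ\chi^{-1}\circ\psi^{-1}=\mathrm{id}+\lambda\mu[U,W]+O\big(|\lambda\mu|(|\lambda|+|\mu|)\big). \tag{8.1}$$

Fix a small $\ell$ and put $\varsigma=\alpha/(2m)$. For a word $I$ of length $k\le m$, apply Part 1 with $r=\ell^{1/k}$ and iterate (8.1). This produces a map $\psi_I$ with

$$\psi_I=\mathrm{id}+\ell U_I+O(\ell^{1+1/m}),\qquad\mathcal N(\psi_I)\le C\ell^{\varsigma}\mathcal E^{1/2}.$$

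Here $U_I$ is the corresponding bracket of the fields $\sigma\zeta_j$. Each $V_I$ is a combination of the $U_J$ with bounded coefficients. So the $U_I$ span $\mathbb R^N$ uniformly, by [HV].

Let $\varpi(\ell)=\sup_{|h|\le\ell}\|\Delta_hv\|_{L^2}$. Fix a large $M$. Take $\ell\le\ell_0(M)$ and $|h|\le M\ell$. In what follows, $C$ does not depend on $M$.

Cut $\mathbb R^N$ into cubes of side $\ell$. On each cube, choose integers $k_I$ with $|k_I|\le CM$ and $|h-\ell\sum k_IU_I(x)|\le C\ell$. Define $\Psi$ on that cube as the composition of the maps $\psi_I^{k_I}$. At most $C_M$ different compositions occur, so

$$\|v\circ\Psi-v\|_{L^2}\le C_M\ell^\varsigma\mathcal E^{1/2},\qquad|\Psi(x)-x-h|\le C\ell .$$

On each cube, $\Psi$ is injective with Jacobian at least $1/2$. Each point lies in the image of at most $C$ cubes. Hence $\int f\circ\Psi\le C\int f$ for every $f\ge0$.

Let $\mathcal D(y)$ be the mean of $|\Delta_{h'}v(y)|^2$ over $|h'|\le2C\ell$. Comparing both values with those of $v$ on a common ball gives
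$$|v(\Psi(x))-v(x+h)|^2\le C\big(\mathcal D(\Psi(x))+\mathcal D(x+h)\big).$$
We integrate and use the subadditivity of $\varpi$. This yields

$$\varpi(M\ell)\le C_M\ell^\varsigma\mathcal E^{1/2}+C\varpi(\ell),\qquad\ell\le\ell_0(M).$$

Since $v\in H^1$ and $\varsigma\le1$, the quantity $S=\sup_{\ell>0}\ell^{-\varsigma}\varpi(\ell)$ is finite. Using $\varpi\le2\|v\|_{L^2}$ at large scales, we obtain
$$S\le C_M\big(\mathcal E^{1/2}+\|v\|_{L^2}\big)+CM^{-\varsigma}S .$$
Choosing $M$ with $CM^{-\varsigma}\le1/2$ completes the proof. ∎

## Bibliography

[B] A. Bellaïche. The tangent space in sub-Riemannian geometry. In *Sub-Riemannian Geometry*, Progr. Math. 144, Birkhäuser, 1996.

[C] P.-É. Chaudru de Raynal. Weak regularization by stochastic drift: result and counter example. *Discrete Contin. Dyn. Syst.* 38, 2018.

[CHM] P.-É. Chaudru de Raynal, I. Honoré, S. Menozzi. Strong regularization by Brownian noise propagating through a weak Hörmander structure. arXiv:1810.12225.

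[CM] P.-É. Chaudru de Raynal, S. Menozzi. Regularization effects of a noise propagating through a chain of differential equations: an almost sharp result. arXiv:1710.03620.

[CZZ] Z.-Q. Chen, X. Zhang, G. Zhao. Well-posedness of supercritical SDE driven by Lévy processes with irregular drifts. arXiv:1709.04632.

[DF] A. Debussche, N. Fournier. Existence of densities for stable-like driven SDE's with Hölder continuous coefficients. *J. Funct. Anal.* 264, 2013.

[DM] F. Delarue, S. Menozzi. Density estimates for a random noise propagating through a chain of differential equations. *J. Funct. Anal.* 259, 2010.

[H] L. Hörmander. Hypoelliptic second order differential equations. *Acta Math.* 119, 1967.

[HR] E. Hess-Childs, K. Rowan. Sharp pathwise nonuniqueness for additive SDEs. arXiv:2604.23883.

[HW] X. Huang, F.-Y. Wang. Degenerate SDEs with singular drift and applications to Heisenberg groups. arXiv:1710.01043.

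[HWZ] Z. Hao, M. Wu, X. Zhang. Schauder estimates for nonlocal kinetic equations and applications. *J. Math. Pures Appl.* 140, 2020.

[KPP] T. G. Kurtz, É. Pardoux, P. Protter. Stratonovich stochastic differential equations driven by general semimartingales. *Ann. Inst. H. Poincaré Probab. Statist.* 31, 1995.

[Ku] H. Kunita. Stochastic differential equations based on Lévy processes and stochastic flows of diffeomorphisms. In *Real and Stochastic Analysis*, Birkhäuser, 2004.

[Kz] T. G. Kurtz. Weak and strong solutions of general stochastic models. *Electron. Commun. Probab.* 19, 2014.

[L] K. Lê. A stochastic sewing lemma and applications. *Electron. J. Probab.* 25, 2020.

[M] L. Marino. *Weak regularization by degenerate Lévy noise and its applications.* PhD thesis, Université Paris-Saclay, 2021. arXiv:2111.03379.

[MM] L. Marino, S. Menozzi. Weak well-posedness for a class of degenerate Lévy-driven SDEs with Hölder continuous coefficients. arXiv:2107.04325.

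[Na] J. Nash. Continuity of solutions of parabolic and elliptic equations. *Amer. J. Math.* 80, 1958.

[Nam] K. Nam. Hypoelliptic diffusions with singular drifts. arXiv:1806.10172.

[P] E. Priola. Pathwise uniqueness for singular SDEs driven by stable processes. *Osaka J. Math.* 49, 2012.

[TTW] H. Tanaka, M. Tsuchiya, S. Watanabe. Perturbation of drift-type for Lévy processes. *J. Math. Kyoto Univ.* 14, 1974.

[V] A. Yu. Veretennikov. Strong solutions and explicit formulas for solutions of stochastic integral equations. *Mat. Sb.* 111, 1980.

[Z] A. K. Zvonkin. A transformation of the phase space of a diffusion process that removes the drift. *Mat. Sb.* 93, 1974.

[Zh] G. Zhao. Weak uniqueness for SDEs driven by supercritical stable processes with Hölder drifts. arXiv:1711.05005.
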